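# Stability of decay rates of oscillatory integral operators, and estimates for one-sided singularities

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that the $L^2$ decay rate of an oscillatory integral operator with holomorphic phase is stable under perturbation of the phase, in every dimension. The rate is identified as a limit of minimal exponents of an explicit sequence of hypersurfaces. The same invariant gives decay estimates for real phases which are uniform under smooth perturbations. As a consequence, any smooth phase $S(x,y)$ has decay rate at least half the log canonical threshold of the fibers of $y\to\nabla_xS(x,y)$. This proves, up to a factor $\lambda^\varepsilon$, the conjecture of Greenleaf and Seeger on one-sided singularities of finite type, and extends it to arbitrary corank.

## 1. Introduction

This paper is concerned with the norm on $L^2$, for large $\lambda$, of the operators

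$$(1.1)\qquad T_\lambda f(x)=\int_{\mathbb R^n}e^{i\lambda S(x,y)}\chi(x,y)f(y)\,dy,\qquad x\in\mathbb R^m,$$

where $S$ is a smooth real function and $\chi$ is a smooth cutoff. These norms govern the Sobolev regularity of Radon transforms and Fourier integral operators. When $m=n=d$ and $h=\det\nabla_x\nabla_yS$ does not vanish, Hörmander [13] showed that $\|T_\lambda\|=O(\lambda^{-d/2})$. For $m=n=1$, the sharp rate is known from the work of Phong and Stein [18], Rychkov [20], and Greenblatt [7]. In higher dimensions it is known only for special classes of phases; see [8] and the survey [12].

A basic question is how much can be deduced from just one of the two projections of the canonical relation, say $\pi_L(x,y)=(x,\nabla_xS(x,y))$. Suppose that $m=n=d$ and that $\pi_L$ has corank at most one. Locally, let $V$ be a nonvanishing vector field in the $y$ variables which annihilates $d-1$ components of $\nabla_xS$ with independent $y$-gradients. One says that $\pi_L$ has *type at most $r$* if, at each point, $V^jh\neq0$ for some $j\le r$. Greenleaf and Seeger conjectured (see [12]) that this condition alone implies

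$$(1.2)\qquad \|T_\lambda\|\le C\lambda^{-\frac{d-1}{2}-\frac1{2r+2}}.$$

They established (1.2) for folds, cusps, and swallowtails, which are the cases $r\le3$ [9], [10], [11]. Comech [3] obtained sharp bounds for all $r$ when the other projection is a fold. To our knowledge, the exponent in (1.2) has not been obtained in general for any $r\ge4$.

We shall deduce this exponent from the solution of a second problem, namely the stability of decay rates under perturbation of the phase. For scalar integrals, stability holds in two real variables (Karpushkin [14]) and fails in three (Varchenko [23]). For integrals of negative powers of holomorphic functions it holds in all dimensions [6], [19]. For operators, uniform estimates in one variable are available [2], but we know of no general stability theorem in higher dimensions.

To state our results, let $S$ be holomorphic on a polydisk $D$ centered at $0\in\mathbb C^m\times\mathbb C^n$. For $\lambda\in\mathbb C$ and a cube $Q=X\times Y\subset D$, let $T^{\mathbb C}_\lambda(S;Q):L^2(Y)\to L^2(X)$ be the operator with kernel $e^{i\,\mathrm{Re}(\lambda S(x,y))}$. The *decay rate* $\delta(S)$ is the supremum of all $\delta$ such that $\|T^{\mathbb C}_\lambda(S;Q)\|=O(|\lambda|^{-\delta})$ for some cube $Q$ centered at $0$.

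MAIN THEOREM. *For each $\varepsilon>0$ there exist a cube $Q$ centered at $0$ and constants $\rho,C>0$ such that*

$$(1.3)\qquad \|T^{\mathbb C}_\lambda(S';Q)\|\le C|\lambda|^{-\delta(S)+\varepsilon},\qquad |\lambda|\ge1,$$

*for every holomorphic $S'$ on $D$ with $\sup_D|S'-S|<\rho$. In particular, $\delta(S)$ is lower semicontinuous in $S$.*

The proof gives an algebraic formula for $\delta(S)$ (Theorem 2), and a stable estimate for real phases in terms of the same invariant (Theorem 1). After a dilation in $x$, every phase becomes a small perturbation of one which is linear in $x$. Stability therefore leads to

$$(1.4)\qquad \|T_\lambda\|\le C_\varepsilon\lambda^{-c/2+\varepsilon}$$

for an arbitrary smooth real phase, where $c$ is a lower bound for the log canonical thresholds of the fibers of $y\to\nabla_xS(x,y)$ (Theorem 3). For type at most $r$ we can take $c=d-1+\frac1{r+1}$, which gives the exponent in (1.2). The method does not remove the factor $\lambda^\varepsilon$, so we do not obtain the endpoint form of (1.2).

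The argument combines two known devices. The first is to estimate a norm by the trace of a high power, which here is a scalar oscillatory integral in many variables. The second is to treat the deformation parameters as extra variables and apply a restriction theorem, obtaining a bound on average over the parameters. This is the scheme of Siu's lemma [19, Appendix] and of [6], where the restriction theorem is that of Ohsawa and Takegoshi. Our traces decay much faster than $\lambda^{-1}$, beyond what integrability exponents detect, so we use instead the restriction theorem of Mustaţă and Popa [17] for Saito's minimal exponent. The idea that complex exponents should control uniform estimates for real scalar integrals appears in [1].

Section 2 collects the facts about minimal exponents which we need. Real phases are treated in Section 3, and holomorphic phases in Section 4. Section 5 contains the one-sided estimates and their consequence for Fourier integral operators.

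## 2. Minimal exponents and scalar integrals

A. *Known results.* Let $f\not\equiv0$ be a holomorphic germ at $0\in\mathbb C^\nu$ with $f(0)=0$. Its Bernstein polynomial $b(s)$ is the monic polynomial of least degree such that

$$(2.1)\qquad P(s)f^{s+1}=b(s)f^s$$

for some holomorphic differential operator $P(s)$ depending polynomially on $s$. Its roots are negative rational numbers, and $b(s)=(s+1)\tilde b(s)$ for a polynomial $\tilde b$. The *minimal exponent* $\alpha(f)$ is the negative of the largest root of $\tilde b$, and is $\infty$ if $\tilde b=1$. We set $\alpha(0)=0$. For a real-analytic germ, $\alpha(f)$ is the minimal exponent of the complexification.

For a vector $g=(g_i)$ of holomorphic germs vanishing at $0$, the *log canonical threshold* $\mathrm{lct}(g)$ is the supremum of all $c$ for which $(\sum|g_i|^2)^{-c}$ is integrable near $0$. It depends only on the ideal generated by the $g_i$, and we set $\mathrm{lct}(0)=0$.

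We shall use the following results.

(a) If $L$ is a linear subspace and $f|_L\not\equiv0$, then $\alpha(f)\ge\alpha(f|_L)$. This is [17, Theorem E]; see [22] for the analytic setting. Section 5 requires only the polynomial case.

(b) For nonzero germs in disjoint sets of variables, $\alpha(f(z)+g(w))=\alpha(f)+\alpha(g)$. If $df(0)=0$, then $\alpha(f)\le\nu/2$. See [21] and [15].

(c) If the $g_i$ are polynomials vanishing at $0$, then $\alpha\big(\sum u_ig_i(z)\big)\ge\mathrm{lct}(g)$, the $u_i$ being new variables. This follows from Mustaţă's theorem [16] that the reduced Bernstein polynomial of $\sum u_ig_i$ is the Bernstein polynomial of the ideal $(g_i)$, whose largest root is minus the log canonical threshold.

(d) If $f\not\equiv 0$ and $\alpha(f)<\infty$, then every neighborhood of $0$ supports a test function $\varphi$ for which the meromorphic continuation of $\Gamma(s+1)^{-1}\int|f|^{2s}\varphi\,dV$ has a pole at $s=-\alpha(f)$. This is a theorem of Davis, Lőrincz, and Yang [4].

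(e) The log canonical threshold does not increase under restriction to a linear subspace, and $\mathrm{lct}(g(z),g'(w))=\mathrm{lct}(g)+\mathrm{lct}(g')$ for disjoint sets of variables [6].

B. *Decay of scalar integrals.* The next lemma is a form of the classical relation between Bernstein polynomials and asymptotic expansions. We include a proof because it is essential for us that the root $-1$ plays no role.

LEMMA 2.1. *Let $f\not\equiv0$ be real-valued and real-analytic near $0\in\mathbb R^\nu$, with $f(0)=0$. There is a neighborhood $U$ of $0$ such that*

$$I_\varphi(\lambda)=\int e^{i\lambda f}\varphi\,dz=O(\lambda^{-a}),\qquad\lambda\to+\infty,$$

*for all $\varphi\in C_0^\infty(U)$ and all $a<\alpha(f)$.*

*Proof.* Let $\theta=\lambda\,\partial/\partial\lambda$. By (2.1), $P(j-1)f^j=j\,\tilde b(j-1)f^{j-1}$ for all integers $j\ge0$, the right side being $0$ when $j=0$. Comparing power series in $\lambda$, we find

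$$(2.2)\qquad \tilde b(\theta)e^{i\lambda f}=(i\lambda)^{-1}P(\theta-1)e^{i\lambda f}.$$

Take $U$ so small that (2.1) holds on it. Integration by parts gives a finite sum

$$(2.3)\qquad \tilde b(\theta)I_\varphi=\lambda^{-1}\sum_j\theta^jI_{\varphi_j},\qquad\varphi_j\in C_0^\infty(U).$$

For $U$ small, each $I_\varphi$ has an asymptotic expansion in terms $\lambda^{-a}(\log\lambda)^l$, with $0\le l<\nu$ and with $a$ in finitely many arithmetic progressions of positive numbers independent of $\varphi$ [1, Chapter 6]. Since $\theta I_\varphi=i\lambda I_{f\varphi}$ also has an expansion, these expansions can be differentiated term by term.

If all of them vanish, there is nothing to prove. Otherwise, let $a_0$ be the least exponent which occurs for any $\varphi$, and choose $\varphi$ such that $I_\varphi$ has leading term $C\lambda^{-a_0}(\log\lambda)^l$ with $C\ne0$. The right side of (2.3) is $O(\lambda^{-a_0-1/2})$. On the left side, the coefficient of $\lambda^{-a_0}(\log\lambda)^l$ is $C\tilde b(-a_0)$. Hence $\tilde b(-a_0)=0$, and $a_0\ge\alpha(f)$. $\square$

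Over the complex numbers there is a converse.

LEMMA 2.2. *Let $f\not\equiv0$ be holomorphic near $0\in\mathbb C^\nu$, with $f(0)=0$, and let $a>0$. Suppose that for every test function $\varphi$ supported in some fixed neighborhood of $0$,*

$$J_\varphi(\lambda)=\int e^{i\,\mathrm{Re}(\lambda f)}\varphi\,dV=O(|\lambda|^{-2a}),\qquad\lambda\in\mathbb C.$$

*Then $\alpha(f)\ge a$.*

*Proof.* For $w\in\mathbb C\setminus\{0\}$, $s<0$, and $\tau>0$, we have

$$\Gamma(-s)|w|^{2s}=\int_0^\infty\tau^{-s-1}e^{-\tau|w|^2}d\tau,\qquad e^{-\tau|w|^2}=\frac1{4\pi\tau}\int_{\mathbb C}e^{-|\lambda|^2/4\tau}e^{i\,\mathrm{Re}(\lambda w)}dV(\lambda).$$

Set $w=f$ and integrate against $\varphi$. For $s<0$ close to $0$, Fubini's theorem gives

$$(2.4)\qquad\frac1{\Gamma(s+1)}\int|f|^{2s}\varphi\,dV=\frac{4^s}{\pi\,\Gamma(-s)}\int_{\mathbb C}|\lambda|^{-2s-2}J_\varphi(\lambda)\,dV(\lambda).$$

The right side is holomorphic for $-a<\mathrm{Re}\,s<0$. By (d), this strip does not contain $-\alpha(f)$. $\square$

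## 3. Cyclic phases and uniform estimates

A. *Notation.* Put $N=m+n$. For a box $Q=X\times Y\subset\mathbb R^m\times\mathbb R^n$, let $T_\lambda(S;Q):L^2(Y)\to L^2(X)$ be the operator with kernel $e^{i\lambda S(x,y)}$. Its norm has the following elementary properties.

- It increases with $Q$, and is subadditive under partitions of $Q$ into boxes.
- It is unchanged if a real function of $x$ alone, or of $y$ alone, is added to $S$.
- If $\chi$ is supported in the interior of $Q$, then the operator (1.1) has norm at most $C_Q\|\chi\|_{C^{N+1}}\|T_\lambda(S;Q)\|$. To see this, expand $\chi$ in a Fourier series on $Q$.

*Definition* 3.1. Let $S$ be a real-analytic or holomorphic germ at the origin. For $k\ge2$, its $k$-th *cyclic phase* is the function of $kN$ variables

$$(3.1)\qquad\Phi_k[S]=\sum_{j=1}^k\big(S(x_j,y_j)-S(x_j,y_{j+1})\big),\qquad y_{k+1}=y_1.$$

We set

$$(3.2)\qquad\alpha_k(S)=\alpha(\Phi_k[S]),\qquad\beta(S)=\limsup_{k\to\infty}\frac{\alpha_k(S)}{2k}.$$

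The function $\Phi_k[S]$ vanishes to second order at $0$, so $0\le\beta(S)\le N/4$ by (b). It vanishes identically only if $S$ is the sum of a function of $x$ and a function of $y$, as one sees by setting $x_j=y_j=0$ for $j\ge2$.

B. *The uniform estimate.* In the next theorem it is important that the number of derivatives does not depend on $S$.

THEOREM 1. *Let $S$ be real-valued and real-analytic near $0\in\mathbb R^m\times\mathbb R^n$. Let $0\le b\le\beta(S)$ and $\varepsilon>0$, and put $M=\lceil2N(b+1)/\varepsilon\rceil$. There exist a cube $Q_0$ centered at $0$ and constants $\rho,C>0$ such that*

$$(3.3)\qquad\|T_\lambda(S+R;Q)\|\le C\lambda^{-b+\varepsilon},\qquad\lambda\ge1,$$

*for every cube $Q\subset Q_0$ and every real function $R$ with $\|R\|_{C^{M+1}(Q)}\le\rho$.*

We may assume that $b>\varepsilon$. We first treat polynomial perturbations. Let $P_c$ be the real polynomial in $(x,y)$ of degree at most $M$ with coefficient vector $c\in\mathbb R^L$.

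LEMMA 3.1. *There exist a cube $Q_0$ centered at $0$, of side at most $1$, and constants $r,C>0$ such that*

$$(3.4)\qquad\|T_\lambda(S+P_c;Q_0)\|\le C\lambda^{-b+\varepsilon/2}\qquad\text{for }|c|\le r,\ \lambda\ge1.$$

*Proof.* By (3.2), we can fix $k\ge2$ such that

$$(3.5)\qquad\frac{\alpha_k(S)-1-L(b+1)}{2k}\ge b-\frac\varepsilon2.$$

Write $z=(x_1,y_1,\dots,x_k,y_k)$, and consider $\Phi(z,c)=\Phi_k[S+P_c](z)$ as a real-analytic germ in all $kN+L$ variables. Its restriction to $c=0$ is $\Phi_k[S]$, which is nonzero by (3.5). Thus (a) gives

$$(3.6)\qquad\alpha(\Phi)\ge\alpha_k(S).$$

Let $U$ be the neighborhood provided by Lemma 2.1 for $\Phi$. Choose nonnegative test functions $\psi_1(x)$, $\psi_2(y)$, $\psi_3(c)$, equal to $1$ near the respective origins, with supports so small that

$$\varphi(z,c)=\psi_3(c)\prod_{j=1}^k\psi_1(x_j)^2\psi_2(y_j)^2$$

is supported in $U$. Choose $Q_0$ and $r$ so that $\psi_1\psi_2=1$ on $Q_0$ and $\psi_3=1$ for $|c|\le2r$.

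Let $A_c$ be the operator with kernel $\psi_1(x)e^{i\lambda(S+P_c)(x,y)}\psi_2(y)$. Its norm dominates the left side of (3.4). Since $A_c^*A_c$ is positive, $\|A_c\|^{2k}\le\mathrm{tr}\,(A_c^*A_c)^k$. Writing out the trace in terms of kernels, and applying Lemma 2.1 and (3.6), we obtain

$$(3.7)\qquad\int\psi_3(c)\|A_c\|^{2k}dc\le\iint e^{i\lambda\Phi(z,c)}\varphi(z,c)\,dz\,dc\le C\lambda^{-\alpha_k(S)+1}.$$

It remains to pass from this average to a fixed $c$ with $|c|\le r$. We may suppose that $\|A_c\|\ge\lambda^{-b}$. The Hilbert–Schmidt bound gives $\|A_{c'}-A_c\|\le C_1\lambda|c'-c|$. Hence $\|A_{c'}\|\ge\frac12\|A_c\|$ on the ball

$$|c'-c|\le\min\big(r,(2C_1)^{-1}\big)\lambda^{-b-1}.$$

On this ball $\psi_3=1$, and its volume is a constant multiple of $\lambda^{-L(b+1)}$. It follows from (3.7) that

$$\|A_c\|^{2k}\le C\lambda^{-\alpha_k(S)+1+L(b+1)}.$$

Taking $2k$-th roots and using (3.5) gives (3.4). $\square$

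*Proof of Theorem* 1. Let $\eta=\varepsilon/(2N)$, so that $\eta(M+1)\ge b+1$. Divide $Q$ into $\lceil\lambda^\eta\rceil^N\le2^N\lambda^{\varepsilon/2}$ congruent cubes $Q'$, each of side at most $\lambda^{-\eta}$. For a given $Q'$, let $P_c$ be the Taylor polynomial of $R$ of degree $M$ at the center of $Q'$. Then $|c|\le C_{M,N}\,\rho$, which is at most $r$ if $\rho$ is small. On $Q'$ we have

$$|e^{i\lambda R}-e^{i\lambda P_c}|\le C\lambda^{1-\eta(M+1)}\le C\lambda^{-b}.$$

By the Hilbert–Schmidt bound and Lemma 3.1,

$$\|T_\lambda(S+R;Q')\|\le\|T_\lambda(S+P_c;Q_0)\|+C\lambda^{-b}\le C\lambda^{-b+\varepsilon/2}.$$

Summing over the cubes $Q'$ gives (3.3). $\square$

## 4. Stability for holomorphic phases

For holomorphic phases, the exponent furnished by Theorem 1 is the exact one. The following statement contains the Main Theorem.

THEOREM 2. *Let $S$ be holomorphic on $D$. Then*

$$(4.1)\qquad\delta(S)=2\beta(S)=\lim_{k\to\infty}\frac{\alpha_k(S)}k,$$

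*and the uniform estimate (1.3) holds.*

*Proof.* If $S$ is the sum of a function of $x$ and a function of $y$, all terms in (4.1) are $0$ and (1.3) is trivial. We assume therefore that $\Phi_k[S]\not\equiv0$ for all $k\ge2$.

*Upper bounds for the norm.* For real $\vartheta$, regard $S^\vartheta=\mathrm{Re}(e^{i\vartheta}S)$ as a real-analytic phase on $\mathbb R^{2m}\times\mathbb R^{2n}$. Put $f=\Phi_k[S]$ and $f^*(w)=\overline{f(\bar w)}$. After a linear change of variables, the complexification of $\Phi_k[S^\vartheta]$ is

$$\tfrac12e^{i\vartheta}f(z)+\tfrac12e^{-i\vartheta}f^*(w).$$

Conjugating (2.1) shows that $\alpha(f^*)=\alpha(f)$. By (b), $\alpha_k(S^\vartheta)=2\alpha_k(S)$, and so $\beta(S^\vartheta)=2\beta(S)$.

Fix $\vartheta_0$ and apply Theorem 1 to $S^{\vartheta_0}$ with $b=2\beta(S)$, shrinking the cube so that its closure lies in $D$. By the Cauchy estimates, the function $R=\mathrm{Re}(e^{i\vartheta}S')-S^{\vartheta_0}$ satisfies the hypothesis of Theorem 1 whenever $|\vartheta-\vartheta_0|$ and $\sup_D|S'-S|$ are small. Finitely many such ranges of $\vartheta$ cover the circle. Writing $\lambda=|\lambda|e^{i\vartheta}$ and taking the smallest of the corresponding cubes, we obtain

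$$(4.2)\qquad\|T^{\mathbb C}_\lambda(S';Q)\|\le C|\lambda|^{-2\beta(S)+\varepsilon}$$

for all $|\lambda|\ge1$ and all $S'$ close to $S$. In particular, $\delta(S)\ge2\beta(S)$.

*Lower bounds for the minimal exponents.* Suppose that $T=T^{\mathbb C}_\lambda(S;Q)$ has norm $O(|\lambda|^{-\delta})$, where $\delta>0$ and $Q$ is a cube centered at $0$. Let $\varphi$ be a test function supported in the interior of $Q^k$. Expand it in an absolutely convergent Fourier series on $Q^k$. Each character is a product of unimodular functions of the individual variables $x_j$ and $y_j$. The integral over $Q^k$ of such a character against $e^{i\,\mathrm{Re}(\lambda\Phi_k[S])}$ is therefore of the form

$$\mathrm{tr}\,\big(T^*U_kTW_k\cdots T^*U_1TW_1\big),$$

where the $U_j$ and $W_j$ are unitary multiplication operators. We estimate two of the $2k$ factors $T$, $T^*$ in Hilbert–Schmidt norm, which is independent of $\lambda$, and the others in operator norm. Summing the Fourier series gives

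$$(4.3)\qquad\Big|\int e^{i\,\mathrm{Re}(\lambda\Phi_k[S])}\varphi\,dV\Big|\le C_\varphi\|T\|^{2k-2}\le C_\varphi'|\lambda|^{-2(k-1)\delta}.$$

By Lemma 2.2, $\alpha_k(S)\ge(k-1)\delta$. Consequently

$$\delta(S)\le\liminf_{k\to\infty}\frac{\alpha_k(S)}k\le\limsup_{k\to\infty}\frac{\alpha_k(S)}k=2\beta(S)\le\delta(S).$$

This proves (4.1), and (4.2) is now the estimate (1.3). $\square$

*Remark.* Theorems 1 and 2 together say that a real-analytic phase has decay rate at least half that of its complexification, uniformly under small smooth perturbations.

## 5. Estimates for one-sided singularities

A. *The general estimate.* Let $S$ be smooth and real-valued near a point of $\mathbb R^m\times\mathbb R^n$, which we take as the origin. Set

$$(5.1)\qquad F(y)=\nabla_xS(0,y)-\nabla_xS(0,0).$$

Let $F_J$ be the Taylor polynomial of $F$ of degree $J$, and define

$$(5.2)\qquad c(S)=\limsup_{J\to\infty}\ \mathrm{lct}(F_J).$$

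We call $c(S)$ the *threshold of the fiber of $\pi_L$* at the given point. It involves only the terms of $S$ which are linear in $x$.

THEOREM 3. *For each $\varepsilon>0$ there exist a box $Q$ centered at $0$ and a constant $C$ such that*

$$(5.3)\qquad\|T_\lambda(S;Q)\|\le C\lambda^{-c(S)/2+\varepsilon},\qquad\lambda\ge1.$$

*The same estimate, with the same $Q$ and $C$, holds for all real phases in a neighborhood of $S$ in $C^{M+1}(Q)$, for some finite $M$.*

We begin with phases which are linear in $x$.

LEMMA 5.1. *If $G:\mathbb R^n\to\mathbb R^m$ is a polynomial map with $G(0)=0$, then $\beta(x\cdot G(y))\ge\frac12\mathrm{lct}(G)$.*

*Proof.* We may assume that $G\ne0$. The cyclic phase is

$$\sum_{j=1}^kx_j\cdot\big(G(y_j)-G(y_{j+1})\big).$$

By (c), its minimal exponent is at least the threshold of the ideal generated by the components of all the differences $G(y_j)-G(y_{j+1})$. On the subspace $y_1=0$, this ideal is generated by the components of $G(y_2),\dots,G(y_k)$. By (e), we conclude that $\alpha_k\ge(k-1)\,\mathrm{lct}(G)$. Divide by $2k$ and let $k\to\infty$. $\square$

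*Proof of Theorem* 3. We may assume that $c(S)>2\varepsilon$. Put $b=(c(S)-\varepsilon)/2$, and let $M$ be the integer which Theorem 1 assigns to $N$, $b$, and $\varepsilon/2$. Next choose $J\ge M+1$ with $\mathrm{lct}(F_J)\ge2b$, and set

$$S_0(x,y)=x\cdot F_J(y).$$

By Lemma 5.1, $\beta(S_0)\ge b$. Let $Q_0$ and $\rho$ be given by Theorem 1 for $S_0$, $b$, and $\varepsilon/2$.

All derivatives of $x\cdot(F-F_J)(y)$ of order at most $M+1$ vanish at the origin. So there is a cube $Q_1=X\times Y\subset Q_0$, centered at $0$, on which this function has $C^{M+1}$ norm at most $\rho/3$. For $0<t\le1$, put

$$(5.4)\qquad S_t(x,y)=\frac{S(tx,y)-S(0,y)}t-x\cdot\nabla_xS(0,0).$$

As $t\to0$, $S_t$ tends to $x\cdot F(y)$ in $C^{M+1}(Q_1)$. Fix $t$ so that $\|S_t-S_0\|_{C^{M+1}(Q_1)}\le2\rho/3$, and let $Q=(tX)\times Y$.

Suppose that $R$ is real and $\|R\|_{C^{M+1}(Q)}\le t\rho/3$. Then $R_t(x,y)=t^{-1}R(tx,y)$ has $C^{M+1}(Q_1)$ norm at most $\rho/3$. Dilating $x$, and discarding terms which depend on $x$ alone or on $y$ alone, we get

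$$(5.5)\qquad\|T_\lambda(S+R;Q)\|=t^{m/2}\,\|T_{t\lambda}(S_t+R_t;Q_1)\|.$$

The phase $S_t+R_t$ lies within $\rho$ of $S_0$. For $t\lambda\ge1$, Theorem 1 bounds (5.5) by $C\lambda^{-b+\varepsilon/2}=C\lambda^{-c(S)/2+\varepsilon}$. For $1\le\lambda\le1/t$ the bound is trivial. $\square$

B. *Singularities of finite multiplicity.* Let $m=n=d$. The *corank* $\kappa$ of $\pi_L$ at a point is the corank of $\nabla_x\nabla_yS$ there. Its *multiplicity* $\mu$ is the codimension in $\mathbb C[[y]]$ of the ideal $I$ generated by the Taylor series of the components of (5.1). If $\kappa=0$, then $c(S)=d$.

LEMMA 5.2. *If $\kappa\ge1$ and $\mu<\infty$, then $c(S)\ge d-\kappa+\kappa\mu^{-1/\kappa}$.*

*Proof.* The ideal $I$ contains the $\mu$-th power of the maximal ideal. By Nakayama's lemma, the components of $F_J$ generate $I$ for all $J\ge\mu$. Take $d-\kappa$ of these components, with independent differentials, as the first holomorphic coordinates. Then the ideal is generated by these coordinates together with an ideal $I'$ in the remaining $\kappa$ variables. The ideal $I'$ has $\kappa$ generators and codimension $\mu$, so its Samuel multiplicity is $\mu$.

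The inequality of de Fernex, Ein, and Mustaţă [5] states that an ideal of finite codimension in $\kappa$ variables has Samuel multiplicity at least $(\kappa/\mathrm{lct})^\kappa$. Hence $\mathrm{lct}(I')\ge\kappa\mu^{-1/\kappa}$. By (e), $\mathrm{lct}(F_J)=d-\kappa+\mathrm{lct}(I')$. $\square$

THEOREM 4. *Let $T_\lambda$ be the operator (1.1), with $m=n=d$ and $S$ smooth.*

(i) *Suppose that on the support of $\chi$ the projection $\pi_L$ has corank at most one and type at most $r$. Then for every $\varepsilon>0$,*

$$(5.6)\qquad\|T_\lambda\|\le C_\varepsilon\,\lambda^{-\frac{d-1}2-\frac1{2r+2}+\varepsilon},\qquad\lambda\ge1.$$

(ii) *More generally, suppose that on the support of $\chi$ it has corank at most $\kappa$ and multiplicity at most $\mu$, where $\kappa\ge 1$. Then for every $\varepsilon>0$,*

$$(5.7)\qquad\|T_\lambda\|\le C_\varepsilon\,\lambda^{-\frac{d-\kappa}2-\frac\kappa{2\mu^{1/\kappa}}+\varepsilon},\qquad\lambda\ge1.$$

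*No condition is imposed on the other projection.*

*Proof.* The quantity $\kappa(1-\mu^{-1/\kappa})$ is nondecreasing in both $\kappa$ and $\mu$. Thus, in case (ii), Lemma 5.2 shows that the threshold of the fiber is at least $d-\kappa+\kappa\mu^{-1/\kappa}$ at every point of the support of $\chi$. Cover the support by the interiors of finitely many of the boxes given by Theorem 3. A partition of unity then yields (5.7).

For (i), it suffices to check that the multiplicity is at most $r+1$ at each point of corank one. Number the variables so that $u=(F_1,\dots,F_{d-1},y_d)$ is a system of coordinates, where $F_1,\dots,F_d$ now denote the components of (5.1), and $V$ annihilates the first $d-1$. On $\{x=0\}$, the field $V$ is a nonvanishing multiple of $\partial/\partial u_d$, and $h$ is a nonvanishing multiple of $\partial F_d/\partial u_d$. If $j\le r$ is the least integer with $V^jh(0)\ne0$, then $F_d(0,u_d)$ vanishes to order exactly $j+1$. Hence $I=(u_1,\dots,u_{d-1},u_d^{\,j+1})$, which has codimension $j+1$. $\square$

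*Remark.* The exponent in (5.6) is best possible, and so is the one in (5.7) when $\mu=l^\kappa$ for an integer $l$. Take

$$S=\sum_{i\le d-\kappa}x_iy_i+\sum_{i>d-\kappa}x_iy_i^{\,l},$$

with $\chi=1$ near $0$. Let $E$ be the box defined by $|y_i|\le a\lambda^{-1}$ for $i\le d-\kappa$ and $|y_i|\le a\lambda^{-1/l}$ for $i>d-\kappa$, with $a$ small. Then $|T_\lambda1_E|\ge|E|/2$ on a fixed neighborhood of $0$. So $\|T_\lambda\|$ is at least a constant times $|E|^{1/2}$, which has size $\lambda^{-(d-\kappa)/2-\kappa/(2l)}$.

C. *Fourier integral operators.* Consider

$$(5.8)\qquad Af(x)=\int_{\mathbb R^d}e^{iS(x,\xi)}a(x,\xi)\hat f(\xi)\,d\xi,\qquad x\in\mathbb R^d.$$

Here $S$ is real, smooth for $\xi\ne0$, and homogeneous of degree one in $\xi$. The amplitude $a$ is a standard symbol of order $0$, compactly supported in $x$ and vanishing for $|\xi|\le1$.

THEOREM 5. *Suppose that the threshold of the fiber of $(x,\xi)\to(x,\nabla_xS)$ is at least $c$ at each point of a closed conic set containing the support of $a$. Then $A$ is bounded from $H^s$ to $L^2$ for every $s>(d-c)/2$. In particular, for corank at most one and type at most $r$, this holds for every $s>r/(2r+2)$.*

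*Proof.* Decompose $A$ dyadically into operators $A_\lambda$ with $|\xi|\sim\lambda$, and substitute $\xi=\lambda y$. Then $A_\lambda f=\lambda^dT_\lambda[\hat f(\lambda\,\cdot)]$, where $T_\lambda$ has the form (1.1), with amplitudes bounded in $C^{N+1}$ and supported in a fixed compact part of the conic set. Theorem 3 and a partition of unity give $\|T_\lambda\|\le C_\varepsilon\lambda^{-c/2+\varepsilon}$. By Plancherel's theorem, the norm of $A_\lambda$ from $H^s$ to $L^2$ is at most $C_\varepsilon\lambda^{(d-c)/2-s+\varepsilon}$. These bounds are summable when $\varepsilon$ is small. $\square$
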